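\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newcommand{\topic}[1]{\vskip 10pt\noindent{\scshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
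\newcommand{\oS}{\overline S}
\newcommand{\oM}{\overline{\mathcal M}}

\begin{document}
\setcounter{tocdepth}{1}

\title[The transcendence of Betti volumes]{The transcendence of Betti volumes in abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integral of the Betti form over a curve in an abelian scheme is a canonical height over a function field, and is therefore rational. This raises the question whether the top power of the Betti form has a rational integral over subvarieties of every dimension.

We show that it does not. An explicit surface in a product of two families of elliptic curves has volume $8\log 2-5$. As a consequence, the number of its torsion points grows with a transcendental constant.

We also prove that the volume is a period in every dimension, and we determine the $\QQ$-vector space spanned by the volumes of surfaces. In particular, the volume of a surface is either rational or transcendental.
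\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In \cite{Mok}, Mok attached to a family $\cA\to S$ of polarized complex abelian varieties a closed semipositive $(1,1)$-form $\omega_{\cA}$, now called the Betti form. On each fibre it is the invariant representative of the polarization, and it vanishes along torsion sections. For a subvariety $X\subset\cA$ of dimension $d$, we call
\[
\vol(X)=\int_X\omega_{\cA}^{d}
\]
the Betti volume of $X$. The subvarieties of positive volume are the non-degenerate ones, which are central to the work of Dimitrov, Gao and Habegger \cite{DGH} on uniformity in the Mordell--Lang conjecture. In the theory of Yuan and Zhang \cite{YZ}, the volume is the degree of $X$ with respect to the invariant adelic line bundle. When $d$ is the relative dimension of $\cA$, it measures the number of torsion points on $X$.

Several results suggest that this number should be rational. For a curve it is a N\'eron--Tate height over a function field, hence rational; Corvaja, Demeio, Masser and Zannier \cite{CDMZ} study this identity and its relation with torsion values for elliptic schemes. The Chern forms of automorphic bundles, and of Hodge bundles of pure polarized variations, have rational integrals by theorems of Mumford \cite{Mum} and Koll\'ar \cite{Kol}. The Betti form is more singular than these forms. Burgos Gil, Kramer and K\"uhn \cite{BKK} showed that, on the universal elliptic curve, it produces correction terms at the double points of the boundary. Those terms turned out to be rational as well. In general one knows that integrals of this kind are degrees of b-divisors, and so limits of rational numbers \cite{BBHJ,YZ}.

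This leaves the question whether $\vol(X)$ is always rational and, if not, what kind of number it is. As far as we know, the question was open for every $d\ge2$.

In this paper we show that rationality fails in all these dimensions. The basic example is a two-parameter relative of the simultaneous torsion problem of Masser and Zannier \cite{MZ}. The points with $x=1$ on the elliptic curves
\[
y^2=x(x-u)(x-v)\qquad\text{and}\qquad y^2=x(x-u^2)(x-v)
\]
sweep out a surface of volume $8\log2-5$ (Theorem \ref{thm:example}). The number of isolated pairs $(u,v)$ for which both points are killed by $n$ is asymptotic to
\[
\Big(\log 2-\frac58\Big)n^4
\]
(Corollary \ref{cor:count}).

We then describe the numbers that can occur. Every Betti volume is a period in the sense of Kontsevich and Zagier \cite{KZ}, even if $X$ is not defined over a number field (Theorem \ref{thm:formula}). The volumes of surfaces span exactly the $\QQ$-vector space generated by $1$ and the sums
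\[
\sum_{\sigma\colon\QQ(\alpha)\to\RR}\sigma(\beta)\log\sigma(\alpha),
\]
where $\alpha$ is a totally positive algebraic number and $\beta\in\QQ(\alpha)$ (Theorem \ref{thm:surfaces}). The numbers $\alpha$ arise as eigenvalues of the pencil formed by the two logarithms of monodromy at a double point of the boundary. Logarithms appear only when a pencil has two different eigenvalues, which cannot happen for a single elliptic curve. We do not determine the corresponding vector space for $d\ge3$.

Our analysis near the boundary follows Burgos Gil, Holmes and de Jong \cite{BHJ}. The volume formula is a variant of Aluffi's integral formula for Segre classes \cite{Alu}. The description of a correction term as the area under a curve appears in \cite{BKK} for the singularity of the universal elliptic curve. Transcendental volumes of big line bundles on projective varieties were constructed in \cite{KLM} by a different mechanism, in which the bundles are not nef.

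\section{The Betti form}

All varieties are defined over $\CC$, and we write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. In this section we recall the definition of the Betti form and the shape of the period map near the boundary. References are \cite{Mok}, \cite[\S2]{DGH} and \cite[\S2]{BHJ}.

\topic{Betti coordinates.}
Let $\cA\to S$ be a principally polarized abelian scheme of relative dimension $g$ over a smooth variety. A local symplectic basis of homology identifies the fibres with $\CC^g/(\ZZ^g+\tau\ZZ^g)$. The \emph{Betti coordinates} of $w\in\CC^g$ are the vectors $b',b\in\RR^g$ with $w=b'+\tau b$. The Betti form is
\begin{equation}\label{eq:betti}
\omega_{\cA}=\sum_{j=1}^g db'_j\wedge db_j=dd^c\Phi,\qquad
\Phi=2\pi(\im w)^t(\im\tau)^{-1}(\im w).
\end{equation}
It is globally defined and semipositive. It is invariant under $[-1]$ and under translation by torsion sections.

Let $\mathcal L$ be the pull-back of the Poincar\'e bundle along the graph of the polarization, with its canonical metric. Its first Chern form is $2\omega_{\cA}$. In the coordinates $(\tau,w)$ it has a holomorphic frame $e$ with $-\log\|e\|^2=2\Phi$, and this frame is invariant under integral translations of $\tau$ and $w$.

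After a finite \'etale base change, an arbitrary polarization is the pull-back of a principal one by an isogeny. Its Betti form is the corresponding pull-back of \eqref{eq:betti}.

\begin{definition}
A $(1,1)$-form $\omega$ on a smooth quasi-projective variety $S$ is \emph{of Betti type} if its pull-back to some finite \'etale cover $S'$ equals $cP^*\omega_{\cA}$, where $c\in\QQ_{>0}$ and $P$ is a section of a principally polarized abelian scheme $\cA\to S'$.
\end{definition}

These forms are stable under pull-back. Taking products of abelian schemes shows that they are also stable under sums. If $\omega$ is of Betti type and $d=\dim S$, then $\int_S\omega^d$ is a positive rational multiple of the Betti volume of $P(S')$. Conversely, for any subvariety $X\subset\cA$, the tautological section shows that $\omega_{\cA}$ restricts to a form of Betti type on a smooth dense affine open subset of $X$.

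\topic{Degenerations.}
We use the nilpotent orbit theorem for the admissible variation attached to a section. In coordinates it reads as follows; see \cite[\S2]{BHJ}.

\begin{theorem}\label{thm:orbit}
Let $P$ be a section of a principally polarized abelian scheme over $S$. Let $\Delta$ be a polydisc with coordinates $q_1,\dots,q_d$, and put $\Delta^*=\{q_1\cdots q_k\ne0\}$. Consider a holomorphic map $\Delta^*\to S$ that extends to a holomorphic map from $\Delta$ to a projective compactification of $S$, and assume that the monodromy over $\Delta^*$ is unipotent.

Then there are symplectic bases in which the monodromy acts on $\tau$ by translations. In such a basis, for any branch $w$ of the logarithm of $P$, and with $q_i=e^{2\pi\sqrt{-1}z_i}$, we have near the origin
\[
\tau=\sum_{i=1}^k z_iM_i+\tau_0(q),\qquad
w=\sum_{i=1}^k z_iM_ic_i+w_0(q).
\]
Here the $M_i$ are integral positive semidefinite symmetric matrices, the $c_i\in\QQ^g$ satisfy $M_ic_i\in\ZZ^g$, and $\tau_0,w_0$ are holomorphic at the origin.
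\end{theorem}

Note that $\im\tau_0(0)$ is positive definite on the common kernel of the $M_i$. Indeed, for a non-zero vector $b$ in this kernel, the pluriharmonic function $b^t(\im\tau_0)b$ is positive on $\Delta^*$, so the minimum principle applies.

\section{Newton regions and the volume formula}

In this section we attach a convex region to each stratum of the boundary, and we express the volume in terms of these regions.

\topic{Newton regions.}
\begin{definition}
A \emph{quadratic datum} is a family of functions
\[
Q_i(b)=\tfrac12(b-c_i)^tM_i(b-c_i),\qquad i=1,\dots,k,
\]
on $\RR^g$, where the $M_i$ are rational positive semidefinite symmetric matrices and $c_i\in\QQ^g$. Its \emph{energy} and its \emph{Newton region} are
\begin{align*}
\psi(t)&=\inf_{b\in\RR^g}\sum_i t_iQ_i(b)\qquad(t\in\RR^k_{\ge0}),\\
\Gamma&=\{a\in\RR^k\mid\langle a,t\rangle\ge\psi(t)\text{ for all }t\in\RR^k_{\ge0}\}.
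\end{align*}
\end{definition}

\begin{lemma}\label{lem:datum}
A quadratic datum has the following properties.
\begin{enumerate}[(i)]
\item There is a compact set $B\subset\RR^g$ in which the infimum is attained for every $t$.
\item The function $\psi$ is non-negative, concave, homogeneous of degree one and Lipschitz. It vanishes on the coordinate axes. On $\RR^k_{>0}$ it is a rational function with rational coefficients.
\item The set $\Gamma$ is closed, convex and semialgebraic over $\QQ$, and $\psi(t)=\min_{a\in\Gamma}\langle a,t\rangle$. For all large $C$,
\[
\Gamma=(\Gamma\cap[0,C]^k)+\RR^k_{\ge0}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (i) is a classical property of weighted least squares \cite{BT}. Dividing by the common kernel of the $M_i$, we may assume that this kernel is zero. Write each $Q_i$ as a sum of squares $(\ell_e(b)-r_e)^2$ with linear forms $\ell_e$, and give the squares coming from $Q_i$ the weight $t_i$.

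Let $J$ run through the sets of indices for which $(\ell_e)_{e\in J}$ is a basis. Denote by $\delta_J$ its determinant, by $t_J$ the product of its weights, and by $b_J$ the solution of $\ell_e(b)=r_e$ for $e\in J$. For $t\in\RR^k_{>0}$, Cramer's rule and the Cauchy--Binet formula give the minimizer
\[
\frac{\sum_Jt_J\delta_J^2\,b_J}{\sum_Jt_J\delta_J^2}.
\]
It lies in the convex hull $B$ of the $b_J$. For each $b$, the inequality $\min_B\sum t_iQ_i\le\sum t_iQ_i(b)$ extends to $t\in\RR^k_{\ge0}$ by continuity. This proves (i).

Thus $\psi$ is the minimum of the linear forms given by the points of the compact set $Q(B)\subset\RR^k_{\ge0}$, where $Q=(Q_1,\dots,Q_k)$. By separation, $\Gamma=\conv Q(B)+\RR^k_{\ge0}$. The function $\psi$ vanishes on the axes because $Q_i(c_i)=0$. It is rational because the minimizer solves a linear system over $\QQ(t)$. The Tarski--Seidenberg theorem shows that $\Gamma$ is semialgebraic over $\QQ$. The other assertions follow from these descriptions.
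\end{proof}

\topic{Extension to the boundary.}
A \emph{good compactification} of $S$ is a smooth projective variety $\oS\supset S$ whose boundary $D=D_1+\dots+D_N$ has simple normal crossings and for which every non-empty intersection $D_I=\bigcap_{i\in I}D_i$ is connected. One obtains it from any simple normal crossing compactification by blowing up the strata in order of increasing dimension.

For $p\in\oS$, put $I(p)=\{i\mid p\in D_i\}$. For $i\in I(p)$, let $q_i$ be a local equation of $D_i$, and put $t_i=-\log|q_i|^2$. The estimate in the next statement is contained in \cite[Theorem 1.1]{BHJ}. We give a proof in the form that we need.

\begin{proposition}\label{prop:extension}
Let $\omega$ be of Betti type on $S$, and let $\oS$ be a good compactification. Then $\omega$ extends to a closed positive current $T$ on $\oS$ with no mass on $D$, and the following statements hold.
\begin{enumerate}[(i)]
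\item Near each point $p$, a local potential of $T$ satisfies
\begin{equation}\label{eq:potential}
\varphi=-\psi_p\big((t_i)_{i\in I(p)}\big)+O(1),
\end{equation}
where $\psi_p$ is the energy of a quadratic datum.
\item The cohomology class $L$ of $T$ is the class of a $\QQ$-divisor.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $\omega=P^*\omega_{\cA}$ and that $\cA$ has a full level three structure. Then all local monodromies are unipotent. Form the quadratic datum with the $M_i$ and $c_i$ of Theorem \ref{thm:orbit}, and put $Y_0=4\pi\im\tau_0$ and $y_0=4\pi\im w_0$. We have
\[
\Phi=\max_{b\in\RR^g}\big(4\pi\,b^t\im w-2\pi\,b^t(\im\tau)b\big),
\]
and the maximum is attained at the Betti coordinate $b$ of $P$. Since $t_i=4\pi\im z_i$, the function $\varphi=\Phi-\sum t_iQ_i(0)$ is a potential of $\omega$, and for any constant $t_0$,
\begin{align*}
-\varphi&=\min_b\Big(\sum_i(t_i-t_0)Q_i(b)+R_q(b)\Big),\\
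R_q(b)&=t_0\sum_iQ_i(b)+\tfrac12b^tY_0b-b^ty_0.
\end{align*}

Choose $t_0$ so large that the quadratic part of $R_0$ is positive definite. On a small polydisc, the quadratic part of $R_q$ is then uniformly positive definite, the coefficients of $R_q$ are bounded, and $t_i\ge t_0$. With $B$ as in Lemma \ref{lem:datum}, we obtain
\[
\min_{\RR^g}R_q\le-\varphi-\psi\big((t_i-t_0)_i\big)\le\max_BR_q.
\]
As $\psi$ is Lipschitz, this gives \eqref{eq:potential}. The same comparison shows that the minimizer satisfies $R_q(b)\le\max_BR_q$. We record for later use that
\begin{equation}\label{eq:bounded}
\text{the Betti coordinate $b$ of $P$ is bounded near $p$.}
\end{equation}

The function $\varphi$ is plurisubharmonic and bounded above, so it extends across $D$. By Lemma \ref{lem:datum}(ii), it is locally bounded at the smooth points of $D$. Hence $dd^c\varphi$ has no mass on $D$, and these local currents glue to a current $T$.

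Choose finitely many charts covering $\oS$, and an integer $m>0$ that clears the denominators of all the numbers $Q_i(0)$. The local frames
\[
e'=e^{\otimes m}\prod_iq_i^{-2mQ_i(0)}
\]
of $P^*\mathcal L^{\otimes m}$ satisfy $-\log\|e'\|^2=2m\varphi$. Two potentials of $T$ differ by a pluriharmonic function. Hence the transition functions between these frames extend across $D$ as units. They define a holomorphic, and thus algebraic, line bundle on $\oS$ with curvature current $2mT$. This proves (ii).

In general, choose a finite \'etale cover $S'\to S$ on which $\omega$ is a rational multiple of a form of the above kind. Near $p$, this cover acquires a section after a substitution $q_i=\tilde q_i^{\,m}$. We apply the local argument in the coordinates $\til{}q_i$ and average the potential over the deck transformations. This gives (i), with the datum multiplied by a positive rational number.

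Finally, take a good compactification of $S'$ that maps to $\oS$. The push-forward of the current constructed there has no mass on $D$, and it agrees on $S$ with a positive rational multiple of $T$. This gives (ii).
\end{proof}

By homogeneity, \eqref{eq:potential} determines $\psi_p$. In particular, $L$ and $\psi_p$ are additive in $\omega$. Since $\psi_p$ is Lipschitz, the function attached to a nearby point is the restriction of $\psi_p$ to the corresponding face. The strata are connected, so $\psi_p$ depends only on $I=I(p)$. We denote its Newton region by $\Gamma_I\subset\RR^I$. For $J\subset I$ we then have
\begin{equation}\label{eq:faces}
\Gamma_J=\pr_J(\Gamma_I).
\end{equation}

\topic{Monomial ideals.}
Write $a\cdot D=\sum a_iD_i$. A subset of a box in $\RR^N$ or $\ZZ^N$ is \emph{upward closed} if it contains, with any point, all coordinatewise larger points of the box.

\begin{lemma}\label{lem:monomial}
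Let $G=\{0,\dots,h\}^N$. For an upward closed set $U\subset G$, put $\fa_U=\sum_{a\in U}\cO(-a\cdot D)\subset\cO_{\oS}$. For $a\in G$, put $I(a)=\{i\mid a_i<h\}$. Then every line bundle $\mathcal N$ on $\oS$ satisfies
\[
\chi(\mathcal N)-\chi(\mathcal N\otimes\fa_U)=\sum_{a\in G\setminus U}\chi\big(D_{I(a)},\mathcal N(-a\cdot D)\big).
\]
\end{lemma}
\begin{proof}
One passes from $G$ to $U$ by removing minimal elements one at a time. It is therefore enough to show that, if $a$ is minimal in an upward closed set $W$, then
\[
\fa_W/\fa_{W\setminus\{a\}}\cong\cO(-a\cdot D)|_{D_{I(a)}}.
\]
Choose local equations $q_i$ of all the $D_i$, some of which may be units. The quotient is generated by the monomial $q^a$. For $i\in I(a)$, the set $W\setminus\{a\}$ contains the point obtained by raising $a_i$ by one, so $q_i$ annihilates this generator. In particular, the quotient vanishes off $D_{I(a)}$.

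At a point of $D_{I(a)}$, the annihilator is generated by the monomials $\prod_iq_i^{\max(a_i'-a_i,0)}$ with $a'\in W\setminus\{a\}$. By minimality, each such $a'$ has $a'_i>a_i$ for some $i$, and this $i$ belongs to $I(a)$. Thus the annihilator is exactly $(q_i\mid i\in I(a))$.
\end{proof}

\topic{The volume formula.}
Fix an integer $C\ge1$ for which Lemma \ref{lem:datum}(iii) holds for all the $\Gamma_I$.

\begin{theorem}\label{thm:formula}
Let $\omega$ be of Betti type on a variety $S$ of dimension $d$. With the above notation,
\begin{equation}\label{eq:formula}
\int_S\omega^d=L^d-\sum_I\int_{[0,C]^I\setminus\Gamma_I}\Pi_I(a)\,da,
\end{equation}
where $I$ runs through the non-empty sets with $D_I\neq\emptyset$, and
\[
\Pi_I(a)=\frac{d!}{(d-|I|)!}\Big(L-\sum_{i\in I}a_iD_i-C\sum_{j\notin I}D_j\Big)^{d-|I|}\cdot D_I.
\]
In particular, the Betti volume of every subvariety of a polarized abelian scheme is a period.
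\end{theorem}
\begin{proof}
Let $K$ be the set of $a\in[0,C]^N$ such that $\pr_I(a)\in\Gamma_I$ whenever $D_I\ne\emptyset$. It is compact, convex and upward closed. By \eqref{eq:faces} and the choice of $C$, a point of $\Gamma_I\cap[0,C]^I$ extends to a point of $K$ if we set the other coordinates equal to $C$. Hence
\[
\pr_I(K)=\Gamma_I\cap[0,C]^I.
\]

Let $\eta$ be a K\"ahler form representing an ample divisor $H$. It suffices to prove \eqref{eq:formula} with $\omega+\nu\eta$ and $L+\nu H$ in place of $\omega$ and $L$, for all large integers $\nu$. Indeed, both sides are then polynomials in $\nu$, and we may put $\nu=0$. This replacement does not affect \eqref{eq:potential}. We may thus assume that $L-a\cdot D$ is ample for every $a\in[0,C]^N$.

For a compact convex upward closed set $K'\subset[0,C]^N$, let $V(K')$ be the right-hand side of \eqref{eq:formula} with $\pr_I(K')$ in place of $\Gamma_I$. We have to prove that $\int_S\omega^d=V(K)$.

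We first treat polyhedral models. Let $F$ be a non-empty finite set of rational points of the cube, and let $K_F$ be the smallest convex upward closed set containing it. Choose $m$ so divisible that $mF$ and $mL$ are integral and all the divisors $m(L-a\cdot D)$, for $a\in F$, are very ample. Put
\[
\fa=\sum_{a\in F}\cO(-ma\cdot D).
\]
Then $\cO(mL)\otimes\fa$ is generated by global sections $s_j$. The positive current $T_F=\frac1mdd^c\log\sum|s_j|^2$ has class $L$ and is smooth on $S$. Near $p$ its potential is
\begin{equation}\label{eq:model}
-\min_{a\in F}\sum_{i\in I(p)}a_it_i+O(1).
\end{equation}
On the blow-up of $\fa$, the $s_j$ generate a line bundle. Chern--Weil theory and the asymptotic Riemann--Roch formula for this bundle give
\[
\int_ST_F^d=\lim_{n\to\infty,\ m\mid n}\frac{d!}{n^d}\,\chi\big(\cO(nL)\otimes\fa^{n/m}\big).
\]

We apply Lemma \ref{lem:monomial} with $h=nC$. We have $\fa^{n/m}=\fa_U$, where $U$ consists of the points that dominate a sum of $n/m$ elements of $mF$. Every point of $n\conv(F)$ is at bounded distance from such a sum. Fix $I$ and consider the points $a\notin U$ with $I(a)=I$. Up to $O(n^{|I|-1})$ exceptions, their projections $\pr_I(a)/n$ are exactly the points of $\frac1n\ZZ^I$ in $[0,C]^I\setminus\pr_I(K_F)$. By Riemann--Roch on $D_I$, the term of such a point is
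\[
\frac{n^{d-|I|}}{d!}\,\Pi_I\big(\pr_I(a)/n\big)+O(n^{d-|I|-1}).
\]
The sums are therefore Riemann sums, and we conclude that
\[
\int_ST_F^d=V(K_F).
\]

Now let $F_r^+$ and $F_r^-$ be the finite sets obtained from $K$ by rounding all coordinates up, respectively down, to multiples of $1/r$. Then $K_{F_r^+}\subset K\subset K_{F_r^-}$. By \eqref{eq:potential} and \eqref{eq:model}, the current $T$ is less singular than $T_{F_r^+}$ and more singular than $T_{F_r^-}$.

Among closed positive currents in one class whose potentials are locally bounded off a divisor, a less singular current has at least as much non-pluripolar Monge--Amp\`ere mass \cite[Theorem 1.16]{BEGZ}. Our currents are smooth on $S$, so this mass is the integral over $S$. Hence
\[
V(K_{F_r^+})\le\int_S\omega^d\le V(K_{F_r^-}).
\]
Both sequences of convex sets converge to $K$ in the Hausdorff metric, and the same holds for their projections. So both bounds tend to $V(K)$, which proves \eqref{eq:formula}.

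Finally, $L^d$ is rational, the polynomials $\Pi_I$ have rational coefficients, and the domains of integration are bounded and semialgebraic over $\QQ$. Thus the volume is a period.
\end{proof}

For $|I|=1$ we have $\Gamma_I=\RR_{\ge0}$, so only the strata of codimension at least two contribute. For $d=1$ we recover the rationality of the volume of a curve.

\section{The Betti volume of a surface}

In this section $S$ is a surface. For a double point $p$ of the boundary we order the two branches and put $f_p(t)=\psi_p(t,1)$.

\topic{The contribution of a double point.}
\begin{proposition}\label{prop:surface}
Each $f_p$ belongs to $\QQ(t)$ and is a finite, possibly empty, sum
\begin{equation}\label{eq:stieltjes}
f_p(t)=\sum_j\frac{\gamma_jt}{t+\alpha_j}
\end{equation}
with $\gamma_j>0$ and distinct $\alpha_j>0$. If $\omega$ and $\tilde\omega$ are of Betti type, with data $(L,f_p)$ and $(\tilde L,\tilde f_p)$, then
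\begin{equation}\label{eq:surface}
\int_S\omega\wedge\tilde\omega=L\cdot\tilde L-\sum_p\int_0^\infty f_p'(t)\tilde f_p'(t)\,dt.
\end{equation}
\end{proposition}
\begin{proof}
Modulo their common kernel, the two matrices of the datum can be diagonalized simultaneously over $\RR$. Let $\mu_j$ and $\nu_j$ be the diagonal entries, and let $\delta_j$ be the coordinates of $c_1-c_2$. Minimizing in each coordinate gives
\[
\psi_p(t_1,t_2)=\frac12\sum_j\frac{\delta_j^2\mu_j\nu_j\,t_1t_2}{\mu_jt_1+\nu_jt_2}.
\]
Dropping the zero terms and collecting equal ratios $\nu_j/\mu_j$, we obtain \eqref{eq:stieltjes}. By Lemma \ref{lem:datum}, $f_p\in\QQ(t)$.

Write $f=f_p$. The complement of the Newton region in $\RR^2_{\ge0}$ is bounded by the axes and by the arc described by the gradient of $\psi_p$,
\[
(a_1,a_2)=\big(f'(t),\,f(t)-tf'(t)\big),\qquad0<t<\infty.
\]
Its area is
\[
\int a_1\,da_2=-\int_0^\infty tf'f''\,dt=\frac12\int_0^\infty(f')^2\,dt.
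\]
For $|I|=2$ we have $\Pi_I=2$. Thus Theorem \ref{thm:formula} gives \eqref{eq:surface} when $\omega=\tilde\omega$. The general case follows by polarization.
\end{proof}

We will use the elementary integral
\[
J(\alpha,\beta)=\int_0^\infty\Big(\frac{t}{t+\alpha}\Big)'\Big(\frac{t}{t+\beta}\Big)'dt=\int_0^\infty\frac{\alpha\beta\,dt}{(t+\alpha)^2(t+\beta)^2}.
\]
We have $J(\alpha,\alpha)=1/(3\alpha)$, and $J(1,1)=1/3$ is the local term computed in \cite{BKK}. For $\alpha\ne\beta$,
\begin{equation}\label{eq:J}
J(\alpha,\beta)=\frac{\alpha+\beta}{(\alpha-\beta)^2}-\frac{2\alpha\beta}{(\alpha-\beta)^3}\log\frac\alpha\beta.
\end{equation}

\topic{Jacobians.}
For Jacobians the energy is an effective resistance, as shown by Holmes and de Jong \cite{HJ}. We recall the argument in order to fix the normalization.

\begin{lemma}\label{lem:resistance}
Suppose that, near $p$, the abelian scheme is the Jacobian of a family of curves that extends to a nodal family over a polydisc, and that $P$ is the difference of two sections through the smooth locus. Let $\xi\eta=\prod_iq_i^{m_{e,i}}$ be the equation of the family at the node $e$ of the central fibre.

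Give the edge $e$ of the dual graph the resistance $\sum_im_{e,i}t_i$, and let $R(t)$ be the effective resistance between the vertices carrying the two sections. Then $2\psi_p-R$ is linear.
\end{lemma}
\begin{proof}
Choose a symplectic basis such that the vanishing cycles $\delta_e$ lie in the span of its first $g$ elements. Denote the other elements by $\beta_1,\dots,\beta_g$, and let $\gamma$ be a path between the two sections. Put $\ell_e=(\beta_j\cdot\delta_e)_j$ and $r_e=\gamma\cdot\delta_e$. By the Picard--Lefschetz formula,
\[
M_i=\sum_em_{e,i}\,\ell_e\ell_e^t,\qquad M_ic_i=\sum_em_{e,i}\,r_e\ell_e.
\]
Therefore $2Q_i(b)$ and $\sum_em_{e,i}(r_e-\ell_e^tb)^2$ differ by a constant. As $b$ varies, $(r_e-\ell_e^tb)_e$ runs through all unit flows between the two vertices. The least energy of such a flow is $R(t)$, by Thomson's principle.
\end{proof}

\topic{Five points on a line.}
Let
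\[
\cM=\{(u,v)\in\CC^2\mid uv(u-1)(v-1)(u-v)\ne0\}
\]
be the moduli space of five distinct points $(0,\infty,u,v;1)$ on $\PP^1$. Consider the elliptic curve and the point
\[
E_{u,v}\colon y^2=x(x-u)(x-v),\qquad P_{u,v}=\big(1,\sqrt{(1-u)(1-v)}\big).
\]
The pull-back of the Betti form does not depend on the square root, so it defines a form $\omega_0$ of Betti type on $\cM$. By \eqref{eq:betti}, $\omega_0^2=0$. Permuting the first four points changes the pointed curve only by an isomorphism and a translation by a $2$-torsion point. Hence $\omega_0$ is invariant under this action of $\mathfrak S_4$.

The moduli space $\oM$ of stable five-pointed rational curves is a good compactification of $\cM$. It is the blow-up of $\PP^1\times\PP^1$ at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Write $H_u,H_v$ for the classes of the curves $u=\mathrm{const}$ and $v=\mathrm{const}$, and $Z$ for the exceptional curve over $(1,1)$.

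The boundary has one component for each pair of colliding points, and two components meet exactly when the pairs are disjoint. The six components that do not involve the fifth point form three intersecting pairs. We call their intersection points \emph{special}. They are $p_1=(0,\infty)$, $p_2=(\infty,0)$, and the point $p_3\in Z$ given by the direction of $u=v$.

\begin{proposition}\label{prop:five}
For the form $\omega_0$, we have
\[
\psi_p(t_1,t_2)=\frac{t_1t_2}{4(t_1+t_2)}
\]
at the three special points, and $\psi_p=0$ at all other points. Its class is $L_0=\frac14(H_u+H_v-Z)$.
\end{proposition}
\begin{proof}
A double point that is not special lies on a component involving the fifth point. The $j$-invariant is finite at a general point of this component, so the corresponding matrix $M_i$ is zero. Hence $\psi_p=0$.

The special points are permuted transitively by $\mathfrak S_4$, so it suffices to consider $p_1$. There we use the coordinates $q_1=u$, $q_2=1/v$ and the twist $y^2=x(x-u)(1-x/v)$. The line degenerates to a chain of three lines, which carry $\{0,u\}$, $\{1\}$ and $\{v,\infty\}$, with node parameters $q_1$ and $q_2$. The double cover is unramified over the middle component and over the nodes. Its dual graph is therefore a square with resistances $t_1,t_2,t_2,t_1$.

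Take the point over $x=0$ as the origin. It is separated from $P$ by one edge of resistance $t_1$, so
\[
R=\frac{t_1(t_1+2t_2)}{2t_1+2t_2}=\frac{t_1}2+\frac{t_1t_2}{2(t_1+t_2)}.
\]
Since $\psi_p$ vanishes on the axes, Lemma \ref{lem:resistance} gives the first assertion.

Contracting the four components that involve the fifth point gives $\PP^2$. The pull-back of a line is $h=H_u+H_v-Z$. The $\mathfrak S_4$-invariant classes are spanned by $h$ and the class $F$ of a fibre of the map that forgets the fifth point. We have $h^2=1$, $h\cdot F=2$ and $F^2=0$.

Write $L_0=\lambda h+\mu F$. A general fibre is the quotient of an elliptic curve by $\pm1$, and the potentials are bounded near it. Hence $2\lambda=\int_F\omega_0=1/2$. By \eqref{eq:surface},
\[
0=\int_{\cM}\omega_0^2=L_0^2-3\cdot\frac{J(1,1)}{16}=\Big(\frac1{16}+\mu\Big)-\frac1{16}.
\]
Thus $\lambda=1/4$ and $\mu=0$.
\end{proof}

\topic{A transcendental volume.}
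For an integer $m\ge2$, let $S_m$ be the set of $(u,v)$ such that both $(u,v)$ and $(u^m,v)$ lie in $\cM$. Let $\omega_1,\omega_2$ be the two pull-backs of $\omega_0$ to $S_m$.

\begin{theorem}\label{thm:example}
For every $m\ge2$,
\[
\int_{S_m}\omega_1\wedge\omega_2=\frac m{16}-\frac{m(m+1)}{8(m-1)^2}+\frac{m^2\log m}{4(m-1)^3}.
\]
For $m=2$ this equals $\log2-5/8$. The surface $X$ formed by the pairs of points with $x=1$ in the family $E_{u,v}\times E_{u^2,v}$ over $S_2$ has the transcendental volume
\[
\vol(X)=8\log2-5.
\]
\end{theorem}
\begin{proof}
Blow up $\PP^1\times\PP^1$ at the points $(\zeta,1)$ with $\zeta^m=1$, and denote the exceptional curves by $Z_\zeta$. Let $\Sigma$ consist of $p_1$, $p_2$, the point of $Z_1$ in the direction of $v=u$, and the $m$ points of the curves $Z_\zeta$ in the direction of $v=u^m$.

The curves $u=1$, $v=1$, $v=u$ and $v=u^m$ have distinct tangents at $(1,1)$. Hence the points of $\Sigma$ are distinct, and the boundary has normal crossings at each of them. Further blow-ups away from $\Sigma$ give a good compactification of $S_m$ on which the two maps to $\cM$ extend to morphisms $\rho_1,\rho_2$ to $\oM$.

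The preimages of the special points under $\rho_i$ lie in the finite set $\Sigma$. The pull-back of the current extending $\omega_0$ thus has locally bounded potentials off $\Sigma$, and so it is the current that extends $\omega_i$. Its class is $L_i=\rho_i^*L_0$. Using the same letters for total transforms, we get
\[
4L_1=H_u+H_v-Z_1,\qquad4L_2=mH_u+H_v-\sum_\zeta Z_\zeta.
\]
Therefore $16\,L_1\cdot L_2=(m+1)-1=m$.

The only points at which both energies are non-zero are $p_1$ and $p_2$. At each of them, $\rho_2$ is given in the local coordinates by $(q_1,q_2)\mapsto(q_1^m,q_2)$. The two functions in \eqref{eq:surface} are thus
\[
\frac14\cdot\frac t{t+1}\qquad\text{and}\qquad\frac14\cdot\frac t{t+1/m}.
\]
It follows that
\[
16\int_{S_m}\omega_1\wedge\omega_2=m-2J(1,1/m),
\]
and \eqref{eq:J} gives the formula.

The surface $X$ is an \'etale cover of $S_2$ of degree four. It is irreducible because $(1-u)(1-v)$ and $(1-u^2)(1-v)$ are independent modulo squares. Since $\omega_1^2=\omega_2^2=0$,
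\[
\vol(X)=4\int_{S_2}(\omega_1+\omega_2)^2=8\log2-5.
\]
This number is transcendental by Lindemann's theorem.
\end{proof}

Taking the product with a fixed elliptic curve multiplies a volume in dimension $d$ by $d+1$. Hence transcendental volumes occur in every dimension $d\ge2$.

\topic{The space of volumes of surfaces.}
To produce prescribed logarithms we use the classical synthesis of electrical networks by continued fractions, due to Cauer \cite{Cau}.

\begin{lemma}\label{lem:network}
Let $f\in\QQ(t)$ be a non-zero function of the form
\[
f(t)=\lambda t+\mu+\sum_{j=1}^r\frac{\gamma_jt}{t+\alpha_j},
\]
with $\lambda,\mu\ge0$, $\gamma_j>0$ and distinct $\alpha_j>0$. Then $t_2f(t_1/t_2)$ is the effective resistance between two vertices of a connected graph in which the resistance of each edge is a positive rational multiple of $t_1$ or of $t_2$.
\end{lemma}
\begin{proof}
We put $t_1=t$, $t_2=1$ and argue by induction on $r$. The numbers $\lambda$ and $\mu$ are rational, so $\lambda t+\mu$ is realized by edges in series. We may therefore assume that $r\ge1$ and $\lambda=\mu=0$.

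The function $f$ is increasing between its poles. It has a simple zero at $0$ and $r-1$ simple negative zeros $-\alpha_j'$. Thus
\[
\frac1{f(t)}=\frac1{f(\infty)}+\frac1{f'(0)t}+h(t),\qquad h(t)=\sum_{j=1}^{r-1}\frac{\rho_j}{t+\alpha_j'},\quad\rho_j>0.
\]
The first two terms are the conductances of two permitted edges in parallel. If $r=1$, we are done.

Otherwise $h\in\QQ(t)$ is decreasing between its poles and has $r-2$ simple negative zeros. So $1/h$ has $r-2$ finite poles, all negative and with negative residues. It is positive at $0$ and grows linearly at infinity. Hence $1/h$ has the form in the statement. We connect its network in parallel with the two edges.
\end{proof}

Let $\Lambda\subset\RR$ be the $\QQ$-vector space spanned by $1$ and the numbers
\[
\sum_{\sigma\colon\QQ(\alpha)\to\RR}\sigma(\beta)\log\sigma(\alpha),
\]
where $\alpha$ is an algebraic number all of whose conjugates are positive real numbers, and $\beta\in\QQ(\alpha)$.

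\begin{theorem}\label{thm:surfaces}
The Betti volumes of surfaces span $\Lambda$ over $\QQ$. More precisely, every form of Betti type on a surface satisfies
\begin{equation}\label{eq:logpart}
\int_S\omega^2\equiv\sum_p\sum_\alpha\Res_{t=-\alpha}\big(f_p'(t)^2\big)\log\alpha\pmod\QQ,
\end{equation}
where $-\alpha$ runs through the poles of $f_p$. The volume is rational if the right-hand side is zero, and it is transcendental otherwise.
\end{theorem}
\begin{proof}
The function $(f_p')^2\in\QQ(t)$ has only negative poles and is $O(t^{-4})$ at infinity. Its partial fraction expansion can be written as
\[
(f_p')^2=G'+\sum_\alpha\frac{\rho_\alpha}{t+\alpha},\qquad G\in\QQ(t),\quad G(\infty)=0,\quad\sum_\alpha\rho_\alpha=0.
\]
Its integral over $(0,\infty)$ is $-G(0)-\sum\rho_\alpha\log\alpha$. Thus \eqref{eq:surface} gives \eqref{eq:logpart}. The set of pairs $(\alpha,\rho_\alpha)$ is stable under Galois conjugation, so the volume lies in $\Lambda$. By Baker's theorem \cite[Chapter 2]{Bak}, a non-zero linear combination of logarithms of algebraic numbers with algebraic coefficients is transcendental. This proves the last assertion.

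Let $\Lambda'$ be the span of the volumes of surfaces. It contains $\QQ$, since an abelian surface has positive integral volume. Let $\alpha\ne1$ be a totally positive algebraic number, and let $\gamma\in\QQ(\alpha)$ be totally positive. We claim that
\begin{equation}\label{eq:claim}
\sum_\sigma\sigma(\gamma)J(\sigma(\alpha),1)\in\Lambda'.
\end{equation}
By \eqref{eq:J}, this sum differs by a rational number from $\sum\sigma(\beta)\log\sigma(\alpha)$, with $\beta=-2\gamma\alpha/(\alpha-1)^3$. The totally positive elements span $\QQ(\alpha)$ over $\QQ$, so the claim implies $\Lambda'=\Lambda$.

To prove the claim, apply Lemma \ref{lem:network} to
\[
f(t)=\sum_\sigma\frac{\sigma(\gamma)t}{t+\sigma(\alpha)}.
\]
After multiplying all resistances by an integer $n>0$, each edge $e$ has resistance $m_et_{i(e)}$, with $m_e\in\ZZ_{>0}$ and $i(e)\in\{1,2\}$. Choose a stable two-pointed curve with this dual graph, with components of genus two, and with its marked points on the two terminal components.

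An algebraic versal deformation of this curve has \'etale coordinates among which are the smoothing parameters $s_e$ of the nodes. Pull it back by putting $s_e=q_{i(e)}^{m_e}$ and setting the other coordinates equal to zero. We obtain a family over an \'etale neighbourhood of the origin of the $(q_1,q_2)$-plane. After shrinking, it is smooth on the open set $S$ where $q_1q_2\ne0$. Let $\omega$ be the form on $S$ given by the difference of the two marked points.

Take a good compactification $\oS$ that is unchanged near the point $p$ over the origin. Let $D_1,D_2$ be the boundary components through $p$. By Lemma \ref{lem:resistance},
\[
f_p=\frac n2f.
\]

We now isolate the contribution of $p$ by means of a second form. In the semilocal ring of $\oS$ at the double points of the boundary, choose equations $u_1,u_2$ of $D_1,D_2$. Consider the rational map $\rho=(u_1,1/u_2)$ to $\PP^1\times\PP^1$. It is \'etale at $p$ and sends $p$ to $p_1$.

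At every other double point, $u_1$ and $u_2$ are regular and not both zero, because $D_1\cap D_2=\{p\}$. After scaling $u_1$, none of these points maps to $(1,1)$. Near each of them, $\rho$ is therefore a morphism to $\oM$ that avoids the special points.

Put $\tilde\omega=\rho^*\omega_0$ on the open subset $S'\subset S$ where $\rho$ is a morphism to $\cM$. By blowing up $\oS$ away from $p$, we get a good compactification of $S'$. Let $p'\ne p$ be a double point of its boundary. If the image of $p'$ in $\oS$ is not a double point of the old boundary, then $\omega$ has a bounded potential near $p'$. If it is, then $\tilde\omega$ has a bounded potential near $p'$. In both cases, $p'$ does not contribute to \eqref{eq:surface}.

At $p$ we have $\tilde f_p(t)=t/(4(t+1))$, by Proposition \ref{prop:five}. Hence
\[
\int_{S'}\omega\wedge\tilde\omega\equiv-\frac n8\sum_\sigma\sigma(\gamma)J(\sigma(\alpha),1)\pmod\QQ.
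\]
Since $\tilde\omega^2=0$, the left-hand side equals $\frac12\int(\omega+\tilde\omega)^2-\frac12\int\omega^2$, which lies in $\Lambda'$. This proves \eqref{eq:claim}.
\end{proof}

\begin{remark}
If $f_p$ has at most one pole, then $(f_p')^2$ has no residue. This happens whenever the two logarithms of monodromy at $p$ are proportional. So the volume of a surface is rational if $\cA$ has relative dimension one, or if $\cA$ is pulled back from a curve. The example of Theorem \ref{thm:example} thus has the least possible dimension, relative dimension and number of moduli.
\end{remark}

\section{Torsion values and open questions}

In this section we translate the transcendence of the volume into a counting statement, and we list some problems that remain.

\topic{Counting torsion values.}
For $g=1$ the next result is in \cite{CDMZ}. The general case is a routine consequence of the definability of the Betti map.

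\begin{proposition}\label{prop:count}
Let $P$ be a section of a principally polarized abelian scheme of relative dimension $g$ over a smooth quasi-projective variety $S$ of dimension $g$. Let $N_P(n)$ be the number of isolated points of $\{s\in S\mid nP(s)=0\}$. Then
\[
\lim_{n\to\infty}\frac{N_P(n)}{n^{2g}}=\frac{\vol(P(S))}{g!}.
\]
\end{proposition}
\begin{proof}
A finite \'etale cover multiplies both sides by its degree. We may thus assume that the local monodromies on a good compactification are unipotent.

Cover $S$ by finitely many small open polysectors $W_\nu$ in the charts of Theorem \ref{thm:orbit}. On each $W_\nu$, the formulas of that theorem show that a branch $\beta_\nu=(b',b)$ of the Betti coordinates of $P$ is definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$ of \cite{DM}. The coordinate $b$ is bounded by \eqref{eq:bounded}. So is $b'=\re w-(\re\tau)b$, because the $\re z_i$ are bounded on a polysector.

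Choose a partition of $S$ into definable sets $S_\nu\subset W_\nu$. For $\theta\in\RR^{2g}$, let $m(\theta)$ be the number of pairs $(\nu,s)$ such that $s\in S_\nu$ is an isolated point of $\beta_\nu^{-1}(\theta)$. Then
\[
N_P(n)=\sum_{\theta\in\frac1n\ZZ^{2g}}m(\theta).
\]
By o-minimality, $m$ is bounded and definable. It has bounded support, so it is Riemann integrable. Hence $N_P(n)/n^{2g}$ tends to $\int m$.

By \eqref{eq:betti}, the pull-back by $\beta_\nu$ of the standard volume form is the non-negative form $(P^*\omega_{\cA})^g/g!$. Sard's theorem and the change of variables formula now give $\int m=\vol(P(S))/g!$.
\end{proof}

\begin{corollary}\label{cor:count}
Let $N(n)$ be the number of isolated points of the set of $(u,v)\in S_2$ for which $nP_{u,v}=0$ and $nP_{u^2,v}=0$. Then
\[
\lim_{n\to\infty}\frac{N(n)}{n^4}=\log2-\frac58.
\]
In particular, the series $\sum N(n)z^n$ is not a rational function, and $N(n)$ is not eventually a quasi-polynomial.
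\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:count} to the tautological section over the surface $X$ of Theorem \ref{thm:example}. It has $4N(n)$ isolated torsion values killed by $n$, which gives the limit.

It follows that $(1-z)^5\sum N(n)z^n$ tends to $24\log2-15$ as $z\to1^-$. If the series were a rational function, it would lie in $\QQ(z)$, and this limit would be rational.
\end{proof}

\topic{Open questions.}
Theorem \ref{thm:formula} bounds the class of Betti volumes in every dimension, but we have proved a converse only for surfaces.

\begin{enumerate}
\item By taking products, the Betti volumes of all dimensions span a subalgebra of the algebra of periods. Which subalgebra is it? In particular, does it contain all multiple zeta values?
\item Theorem \ref{thm:surfaces} determines a linear span. Which positive elements of $\Lambda$ are rational multiples of the volume of a single surface?
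\item The Betti form is defined for admissible normal functions that do not come from abelian schemes. Is the volume of the Ceresa normal function on the moduli space of curves of genus three irrational?
\end{enumerate}

\end{document}
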